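\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\Tr{\operatorname{Tr}}
\def\CL{\mathcal{L}}
\def\CG{\mathcal{G}}
\def\CB{\mathcal{B}}
\def\CE{\mathcal{E}}
\def\a{\alpha}
\def\g{\gamma}
\def\G{\Gamma}
\def\D{\Delta}
\def\vep{\varepsilon}
\def\vk{\varkappa}
\def\la{\langle}
\def\ra{\rangle}
\def\one{\mathbf{1}}
\def\rr{\mathsf{r}}

\begin{document}
\title{On the Spectral Norm of Large Dilute Wigner Random Matrices:\\
Edge Universality down to the Logarithmic Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $n\times n$ dilute Wigner matrices with symmetrically distributed weights $a_{xy}$ and about $\rho_n$ non-zero elements in each row. We prove that the eigenvalues at the two borders of the spectrum, centred at the spectral radius of the universal cover of the underlying weighted graph, converge to two independent Airy$_1$ processes. For bounded weights this holds as soon as $\liminf\rho_n/\log n$ exceeds the explicit constant below which outliers appear. For $\rho_n=n^\mu$, $0<\mu\le1$, the required tail condition is $t^{2+2/\mu}\P(|a|>t)\to0$, and it cannot be weakened. We also determine the fluctuations of the centring, and hence the limiting law of the spectral norm. The proof is based on moments of order $n^{2/3}$, computed conditionally on the absolute values of the matrix elements.
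\end{abstract}

\section{Introduction}

The semicircle law of E. Wigner \cite{W} describes the global distribution of the eigenvalues of a large real symmetric matrix with independent elements $n^{-1/2}a_{xy}$. Near the border of the spectrum the relevant scale is $n^{-2/3}$. The limiting law on this scale was found by Tracy and Widom \cite{TW} for Gaussian elements. Soshnikov \cite{S} proved its universality by means of high moments, and Lee and Yin \cite{LY} showed that it holds if and only if $t^4\P(|a|>t)\to0$.

In the dilute ensemble each element is kept with probability $\rho/n$. Khorunzhiy \cite{K} considered symmetrically distributed $a_{xy}$ and $\rho=n^{2(1+\epsilon)/3}$. He obtained a universal upper bound for the tail of the spectral norm on the scale $n^{-2/3}$, assuming a finite moment of order greater than $6/\epsilon\ge12$.

Much more is now known when all moments are finite, and without symmetry. The Tracy--Widom law was proved for $\rho\gg n^{2/3}$ in \cite{EKYY} and, with a deterministic shift, for $\rho\gg n^{1/3}$ in \cite{LS}. Below $n^{1/3}$ the leading fluctuations are Gaussian \cite{HLY,HK}. Building on \cite{L}, Huang and Yau \cite{HY} recovered the Tracy--Widom law after a random shift for all $\rho\ge n^\epsilon$. On the other hand, for bounded weights the norm stays at the border of the semicircle until $\rho$ drops to a constant multiple of $\log n$ \cite{ADK1,TY}. To our knowledge, the edge statistics between $\log n$ and $n^\epsilon$ have not been determined. Henheik and Knowles \cite{HeK} recently proved bulk universality for Erd\H os--R\'enyi graphs with $\rho\ge(\log n)^{2+\epsilon}$, and they leave the edge open. For heavy tails and $\rho=n^\mu$, the tail exponent $2+2/\mu$ is known to be critical for the first-order behaviour of the norm \cite{BP,Han}.

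In the present paper we prove edge universality for the ensemble of \cite{K} down to the threshold for outliers, both in the dilution and in the tail of the weights. We keep the symmetry assumption of \cite{K}, so the unsigned adjacency matrix is not covered.

We condition on the absolute values of the elements and average over the signs. A determinant identity of Anantharaman \cite{A} sums all tree-type parts of the walks exactly. What remains are non-backtracking walks weighted by Green functions of the covering tree. We classify them by diagrams, as Feldheim and Sodin \cite{FS} did for Wigner matrices and Sodin \cite{So} did for randomly signed regular graphs. Long chains of a diagram are evaluated by mixing, as in the work of Liu and Zou \cite{LZ}. The two main new steps are the analysis of the covering tree exactly at its spectral radius, and a bound on even walks that holds for all dilutions at once.

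The paper is organized as follows. Section 2 contains the results. In Section 3 we introduce the expansion and state the basic estimates, and in Section 4 we deduce the limit theorems from them. These estimates are proved in Sections 5 and 6. Section 7 shows that the hypotheses are sharp, and Section 8 lists what remains open.

\section{Main results}

Let $H=H^{(n,\rho)}$ be the real symmetric matrix with zero diagonal and
\begin{equation}\label{model}
H_{xy}=a_{xy}b_{xy},\qquad 1\le x<y\le n.
\end{equation}
All variables on the right are independent. The $a_{xy}$ are copies of a fixed symmetric random variable $a$, and $b_{xy}$ equals $\rho^{-1/2}$ with probability $\rho/n$ and $0$ otherwise, where $\rho=\rho_n\le n$. We take $\E a^2=1$, so the border of the semicircle is at $2$; in \cite{K} the matrix is $H/2$. We write $V_4=\E a^4$ and denote the eigenvalues by $\lambda_1\ge\dots\ge\lambda_n$.

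Consider the graph with edges $\{x,y\}$ such that $H_{xy}\ne0$, weighted by $|H_{xy}|$. Its universal cover is a weighted forest with one tree for each component. Let $\CL$ be the norm of the weighted adjacency operator of this forest. It does not depend on the signs of the $H_{xy}$.

Let $\xi_1>\xi_2>\dots$ and $\xi'_1>\xi_2'>\dots$ be two independent Airy$_1$ point processes, so that $\xi_1$ has the GOE Tracy--Widom distribution function $F_1$. Put
\[
\vk=\liminf_{n\to\infty}\frac{\rho_n}{\log n},\qquad
\vk_*=\Big(\sup_{t\ge0}\big(2t+1-\E e^{ta^2}\big)\Big)^{-1}\in(0,\infty].
\]
For $a=\pm1$ we have $\vk_*=1/(\log4-1)$. We call $\rho_n$ \emph{regular} if, for large $n$, the sequence $\rho_n/\log n$ is non-decreasing and $\rho_n/n$ is non-increasing.

\begin{theorem}\label{T1}
Assume that $\vk=\infty$ or $\vk>\vk_*$. If $a$ is unbounded, assume also that $\rho_n$ is regular and that
\begin{equation}\label{tail}
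n\rho_n\,\P(a^2>\delta\rho_n)\to0\qquad\text{for every }\delta>0.
\end{equation}
Then $\CL\to2$ in probability and, for every fixed $j$,
\begin{equation}\label{airy}
n^{2/3}\big(\lambda_i-\CL,\ -\lambda_{n+1-i}-\CL\big)_{i\le j}\ \Rightarrow\ (\xi_i,\xi_i')_{i\le j}.
\end{equation}
The same convergence holds conditionally on any events $\CE_n$ that are determined by the $|H_{xy}|$ and satisfy $\liminf\P(\CE_n)>0$.
\end{theorem}

\begin{theorem}\label{T2}
Assume in addition that $V_4<\infty$. Put $\sigma_n^2=2V_4/(n\rho_n)$, and let $\mathcal N$ be a standard Gaussian variable independent of $\xi,\xi'$. There are constants $L_n=2+O(1/\rho_n)$ such that
\begin{align*}
n^{2/3}(\|H\|-L_n)&\Rightarrow\max(\xi_1,\xi_1')+c\,\mathcal N&&\text{if } n^{2/3}\sigma_n\to c\in[0,\infty),\\
\sigma_n^{-1}(\|H\|-L_n)&\Rightarrow\mathcal N&&\text{if } n^{2/3}\sigma_n\to\infty.
\end{align*}
\end{theorem}

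The hypotheses are sharp in the two principal cases.

\begin{theorem}\label{T3}
{\rm(a)} Let $\rho_n=c_0n^\mu\le n$ with $c_0>0$ and $0<\mu\le1$. The conclusions of Theorem \ref{T1} hold if and only if
\begin{equation}\label{power}
\lim_{t\to\infty}t^{2+2/\mu}\,\P(|a|>t)=0.
\end{equation}
If \eqref{power} fails, then $\limsup\P(\|H\|\ge3)>0$. If it holds and $\mu>2/3$, then
\begin{equation}\label{exact}
\lim_{n\to\infty}\P\big(\|H\|\ge2+xn^{-2/3}\big)=1-F_1(x)^2,\qquad x\in\mathbb R.
\end{equation}

{\rm(b)} Let $a$ be bounded, $\rho_n\to\infty$ and $\limsup\rho_n/\log n<\vk_*$. Then $\P(\|H\|>2+c)\to1$ for some $c>0$.
\end{theorem}

{\it Remarks.}

1. Relation \eqref{exact} replaces the upper bound of \cite[Theorem 2.1]{K} by the exact limit. The moment of order greater than $6/\epsilon$ is replaced by \eqref{power}, whose exponent is $2+3/(1+\epsilon)<5$. For $\mu=1$, \eqref{power} is the condition of \cite{LY}.

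2. If $\P(|a|>t)\le Ce^{-ct^\beta}$ with $0<\beta\le2$, then Theorems \ref{T1} and \ref{T2} apply to every regular $\rho_n\gg(\log n)^{2/\beta}$.

3. Part (b) is a simple consequence of \cite{TY}. It is included to show that $\vk_*$ is the right constant.

\medskip
After truncation we shall deal with the following more general matrices. The elements $H_{xy}$, $x<y$, are independent, with a common symmetric law that may depend on $n$, and the diagonal is zero. Put
\[
S_{xy}=H_{xy}^2,\qquad \Lambda_n(t)=\frac n{\log n}\,\E\big(n^{tS_{12}}-1\big),\qquad\Lambda(t)=\limsup_{n\to\infty}\Lambda_n(t).
\]
{\bf Condition (C).} $S_{12}\le\eta$ for a deterministic $\eta=\eta_n\to0$, and $n\E S_{12}\to1$. Moreover, $\Lambda(t)<\infty$ for all $t>0$, and $2t_0-\Lambda(t_0)>1$ for some $t_0>0$.

\medskip
Our main technical result concerns the variables
\[
X^{\pm}(\chi)=\tfrac12\big(\Tr(H/\CL)^{s}\pm\Tr(H/\CL)^{s+1}\big),\qquad s=2\lfloor\chi n^{2/3}\rfloor,\quad\chi>0.
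\]

\begin{theorem}\label{T4}
There is a function $\mathfrak M$ of finite families of positive numbers, not depending on the ensemble, with the following property. Under {\rm(C)} there are events $\Omega_n$ with $\P(\Omega_n)\to1$ such that, for all $\chi_1,\dots,\chi_r>0$, all signs $\omega_1,\dots,\omega_r$, and all events $\CE_n$ determined by $S$,
\[
\E\Big[\one_{\CE_n\cap\Omega_n}\prod_{i=1}^rX^{\omega_i}(\chi_i)\Big]
=\P(\CE_n)\,\mathfrak M(\chi_i:\omega_i=+)\,\mathfrak M(\chi_i:\omega_i=-)+o(1).
\]
\end{theorem}

\section{The covering tree and non-backtracking walks}

In Sections 3, 5 and 6 we assume (C) and take $n$ large. The letters $c,C$ denote positive constants, and $N\ge1$ denotes a deterministic quantity of size $n^{o(1)}$. All three may change from line to line. We write $\a_x=\sum_yS_{xy}$. A bar denotes the average over the $n$ vertices, and $J$ is the matrix of ones.

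A \emph{path} is a non-backtracking walk $\g=(x_0,\dots,x_k)$ in the complete graph, that is, $x_{i+1}\notin\{x_i,x_{i-1}\}$. Its length is $|\g|=k$. It is a \emph{circuit} if $k\ge3$, $x_k=x_0$ and $x_{k-1}\ne x_1$. If a weight is given on edges, a subscript $\g$ denotes its product along $\g$. A path is \emph{heavy} if $S_\g\ge n^{-9/10}$ and \emph{light} otherwise.

\subsection{Green functions and the trace formula}

On functions of ordered pairs $(x,y)$, including the pairs with $x=y$, define
\[
(Af)_{xy}=\sum_{v\ne x}S_{yv}f_{yv}=\hat f_y-S_{xy}f_{yx},\qquad\text{where }\hat f_y=\sum_vS_{yv}f_{yv}.
\]
Let $g(z)$ be the power series in $1/z$ that solves
\begin{equation}\label{cav}
1/g+Ag=z,
\end{equation}
and put $G_y=g_{yy}$. Then $G_y$ is the diagonal Green function of the cover at a lift of $y$, and $g_{xy}$ is the same function after the branch through $x$ is removed. Only odd powers of $1/z$ occur. The coefficients are non-negative and non-decreasing in $S$, and $\CL$ is the least number such that all these series converge for $|z|>\CL$. From \eqref{cav},
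\begin{equation}\label{sym}
\frac1{g_{xy}}=\frac1{G_y}+S_{xy}g_{yx},\qquad\frac{g_{xy}}{G_y}=\frac{g_{yx}}{G_x}=1-S_{xy}g_{xy}g_{yx}.
\end{equation}
Let $B_z$ be the matrix indexed by oriented edges whose element at $((x,y),(y,v))$ is $H_{yv}g_{yv}(z)$ for $v\ne x$, all other elements being zero. Thus $\Tr B_z^k$ is a sum over circuits of length $k$. We write $[z^{-s}]$ for the coefficient of $z^{-s}$.

\begin{lemma}\label{Ltrace}
Let $t_s=[z^{-s-1}]\sum_yG_y(z)$. Then for $s\ge1$
\begin{equation}\label{trace}
\Tr H^s=t_s+\sum_{k=3}^s\frac sk\,[z^{-s}]\Tr B_z^k.
\end{equation}
\end{lemma}

\begin{proof}
This is a form of the identity of \cite{A}. We derive it from the weighted Ihara--Bass formula \cite{WF}. For a non-backtracking matrix $B$ with weights $u_{xy}$ on oriented edges, that formula reads
\[
\det(1-B)=\det M\prod_{x<y}(1-u_{xy}u_{yx}),\quad
M_{xy}=\frac{-u_{xy}}{1-u_{xy}u_{yx}},\quad M_{xx}=1+\sum_y\frac{u_{xy}u_{yx}}{1-u_{xy}u_{yx}}.
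\]
Take $u_{xy}=H_{xy}g_{xy}$ with $|z|$ large, and put $\varphi_{xy}=S_{xy}g_{xy}G_x$. By \eqref{cav} and \eqref{sym}, $\varphi$ is symmetric and
\[
zG_x=1+\sum_y\varphi_{xy},\qquad\varphi_{xy}(1+\varphi_{xy})=S_{xy}G_xG_y,\qquad M=(z-H)\operatorname{diag}(G).
\]
Hence $\det(1-B_z)=D(z)\det(z-H)$ with $D=\prod_xG_x\prod_{x<y}(1+\varphi_{xy})^{-1}$. Differentiating the first relation and summing over $x$, we get
\[
\sum_xG_x+\sum_x\frac{G_x'}{G_x}+\sum_{x<y}\varphi_{xy}\Big(\frac{G_x'}{G_x}+\frac{G_y'}{G_y}\Big)=2\sum_{x<y}\varphi_{xy}'.
\]
By the second relation, the summand in the third sum is $2\varphi'-\varphi'/(1+\varphi)$. So $D'/D=-\sum_xG_x$, that is, $\log(z^nD)=\sum_{s\ge1}t_s/(sz^s)$. It remains to expand the logarithms of the two determinants in $1/z$.
\end{proof}

\subsection{The tree at its spectral radius}

Outside Subsections 5.2 and 5.3, $g$ and $G$ without an argument are from now on evaluated at $z=\CL$. Put
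\[
\theta_{xy}=(S_{xy}g_{xy}g_{yx})^{1/2},\qquad
p_j(x,y)=\sum_{\g:\,x\to y,\ |\g|=j}\theta_\g^2,\qquad h_y=\frac{\a_y}{2-\a_y}.
\]
By \eqref{sym}, a path $\g$ from $x$ to $y$ satisfies
\begin{equation}\label{gauge}
S_\g^{1/2}g_\g=\theta_\g\,(G_y/G_x)^{1/2}.
\end{equation}

\begin{lemma}\label{Ltree}
There are $\vep>0$, positive integers $\ell=o(\log n)$ and a set of matrices $\CG\subset\CB:=\{S:\ \vep\le\a_y\le2-\vep\text{ for all }y\}$ with the following properties. Statements {\rm(b)--(e)} hold uniformly on $\CG$.

{\rm(a)} A sum of $n-1$ or $n-2$ independent copies of $S_{12}$ lies outside $[3\vep,2-3\vep]$ with probability at most $n^{-1-\vep}$, and $\P(\CB\setminus\CG)=O(n^{-3})$. In particular, $\P(\CG)\to1$.

{\rm(b)} $\|S-J/n\|=o(1)$, and so $\overline{(\a-1)^2}=o(1)$. Heavy paths are shorter than $\ell$, and at most $N$ of them have given endpoints.

{\rm(c)} $\CL=2+o(1)$ and $g_{xy}=(2-\a_y)^{-1}+o(1)$. Moreover,
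\begin{equation}\label{mix}
\sum_yp_j(x,y)\le C\quad(j\ge0),\qquad np_j(x,y)=h_xh_y+o(1)\quad(j\ge\ell).
\end{equation}

{\rm(d)} If $S,S'\in\CG$ differ only at the edge $\{x,y\}$, then
\[
\CL'-\CL=\frac{S'_{xy}-S_{xy}}n\Big(\frac{h_x+h_y}{(2-\a_x)(2-\a_y)}+o(1)\Big).
\]

{\rm(e)} $\CL=2\sqrt{\bar\a}+O\big(\overline{(\a-\bar\a)^2}+n^{-1}\sum_{x,y}S_{xy}^2\big)$.
\end{lemma}

Put $k_*=n^{1/3}\log^2n$. For a sequence $\g$ of $k\ge1$ pairs $e_i=(x_i,y_i)$, for instance the steps of a path, define $q_s(\g)\ge0$ and $\tau(\g)$ by
\[
F(\zeta):=\prod_{i=1}^k\frac{g_{e_i}(\CL e^\zeta)}{g_{e_i}(\CL)}=\sum_sq_s(\g)e^{-s\zeta},\qquad\tau(\g)=\sum_{i=1}^kh_{y_i}.
\]
Note that $q_s(\g)=0$ unless $s\equiv k\pmod2$.

\begin{lemma}\label{Llocal}
The following holds uniformly on $\CG$. If $0<\operatorname{Re}\zeta\le n^{-1/2}$, then
\begin{equation}\label{decay}
|g_e(\CL e^\zeta)|\le e^{-c\sqrt{\operatorname{Re}\zeta}}\,g_e.
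\end{equation}
If $s\asymp n^{2/3}$, $k\le k_*$ and $s\equiv k\pmod2$, then $q_s(\g)\le Cks^{-3/2}e^{-ck^2/s}$. If moreover $k=O(n^{1/3})$, then
\[
q_s(\g)=\sqrt{2/\pi}\;\tau(\g)\,s^{-3/2}e^{-\tau(\g)^2/2s}+o(ks^{-3/2}).
\]
\end{lemma}

Lemmas \ref{Ltree} and \ref{Llocal} are proved in Section 5.

\subsection{Even tuples and diagrams}

An $r$-tuple of paths of positive length is \emph{even} if every non-oriented edge is traversed an even number of times in total. Let $\G$ be the graph formed by the traversed edges. The endpoints of the paths are its \emph{marked} vertices. The \emph{kernel} $K$ consists of the marked vertices and the vertices of degree at least $3$. All other vertices have degree $2$, so $K$ cuts $\G$ into \emph{chains}, and each path is a concatenation of whole chains. A chain is \emph{long} if it has at least $\ell$ edges, and \emph{short} otherwise.

An even $r$-tuple of circuits is \emph{generic} if it has $r$ distinct marked vertices, all of degree $2$, the other kernel vertices have degree $3$, and every chain is long and is traversed exactly twice. Forgetting the labels of the vertices and the lengths of the chains, we obtain its \emph{diagram}, a multigraph with $r$ closed walks on it. A generic tuple is uniquely specified by a diagram, the lengths of the chains, and an injective labelling of the vertices. There are finitely many diagrams with $\mathsf a$ vertices of degree $3$. Each has $|K|=r+\mathsf a$ vertices and $E=r+3\mathsf a/2$ chains.

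\begin{lemma}\label{Lcount}
Fix $r$. Let $n^{1/3}\le k\le n^{1/3}\log^3n$ and $\mathsf x=(k^3/n)^{1/2}$. For a family of even $r$-tuples of total length at most $k$, put $Z=\E\,\one_\CG\sum\theta_{\g_1}\cdots\theta_{\g_r}$. Then

{\rm(a)} $Z\le Cn^{2r}e^{C\mathsf x}$ for the family of all tuples of paths;

{\rm(b)} $Z\le Cn^{-c}k^re^{C\mathsf x}$ for the non-generic tuples of circuits;

{\rm(c)} $Z\le C2^{-\mathsf a_0}k^re^{C\mathsf x}$ for the generic tuples with $\mathsf a\ge\mathsf a_0$, uniformly in $\mathsf a_0\ge0$.
\end{lemma}

Lemma \ref{Lcount} is proved in Section 6.

\section{Proof of main results}

\subsection{Removal of long circuits}

Put $\sigma=n^{-2/3}\log^2n$ and $k_0=\lceil n^{1/3}\log n\rceil$. Given $S$, the signs of the elements are independent and uniform, so only even tuples survive averaging. By \eqref{gauge}, \eqref{decay} and Lemma \ref{Lcount}(a) with $r=2$, the Hilbert--Schmidt norm satisfies
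\[
\E\,\one_\CG\|B_z^j\|_{\rm HS}^2\le\exp\big(C\log^{3/2}n-2cj\sqrt\sigma\big),\qquad z=\CL e^{\sigma+i\vartheta},\quad j\le k_0.
\]
By Cauchy's formula, the maximum of $\|B_z^j\|$ on the circle $|z|=\CL e^{2\sigma}$ is at most $C/\sigma$ times its mean on $|z|=\CL e^\sigma$. Markov's inequality therefore gives an event $\Omega_n\subset\CG$ with $\P(\Omega_n)\to1$ on which
\[
\|B_z^j\|\le\exp\big(C\log^{3/2}n-cj\sqrt\sigma\big)\qquad\text{for all }j\le k_0,\ |z|=\CL e^{2\sigma}.
\]
Since $k_0\sqrt\sigma\ge\log^2n$, submultiplicativity gives $|\Tr B_z^k|\le\exp(-c\log^3n)$ on this circle for all $k>k_*$. For $s=O(n^{2/3})$ we have $e^{2\sigma s}\le\exp(C\log^2n)$. Hence, on $\Omega_n$, the terms with $k>k_*$ in \eqref{trace} have sum $o(\CL^s)$.

It follows that $X^\omega(\chi)=Y^\omega(\chi)+o(1)$ uniformly on $\Omega_n$, where
\begin{equation}\label{Y}
Y^\omega(\chi)=\tfrac12t_s\CL^{-s}+\sum_{\text{circuits},\ |\g|\le k_*}\omega^{|\g|}\operatorname{sgn}(H_\g)\,\theta_\g\,w_\chi(\g),\qquad w_\chi(\g)=\frac{s'}{2|\g|}\,q_{s'}(\g).
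\end{equation}
Here $s'\in\{s,s+1\}$ has the parity of $|\g|$.

\subsection{Proof of Theorem \ref{T4}}

It suffices to prove the assertion with $Y$ in place of $X$ and $\CG$ in place of $\Omega_n$. Indeed, all moments of $\one_\CG Y$ are then bounded, so $\CG\setminus\Omega_n$ contributes $o(1)$.

We have $t_s\CL^{-s}=\sum_y\CL G_y\,q_{s+1}((y,y))$. By Lemmas \ref{Ltree} and \ref{Llocal}, the first term of \eqref{Y} tends to $(4\pi\chi^3)^{-1/2}$ uniformly on $\CG$. Also
\begin{equation}\label{wbound}
0\le w_\chi(\g)\le Cn^{-1/3}\exp(-c|\g|^2n^{-2/3}).
\end{equation}
If $|\g|=tn^{1/3}$ with $t$ bounded and $\tau(\g)/|\g|\to1$, then
\begin{equation}\label{wlim}
n^{1/3}w_\chi(\g)=W_\chi(t)+o(1),\qquad W_\chi(t)=(4\pi\chi)^{-1/2}e^{-t^2/4\chi}.
\end{equation}

Consider the expectation of a product of $r$ of the sums over circuits. It is a sum over even tuples. Group them according to the integer $j$ for which the total length lies in $((j-1)n^{1/3},jn^{1/3}]$. We have $\sum_jj^r\exp(Cj^{3/2}-c(j-1)^2)<\infty$. So, by \eqref{wbound} and Lemma \ref{Lcount}, the non-generic tuples contribute $o(1)$, and the generic ones with $\mathsf a\ge\mathsf a_0$ contribute at most $C2^{-\mathsf a_0}$. It remains to evaluate a fixed diagram.

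Fix the lengths $l_1,\dots,l_E\ge\ell$ of its chains, and let $\G$ be the resulting abstract graph. Consider all maps $\G\to\{1,\dots,n\}$ that are non-backtracking along each chain. Let $Q$ be the measure that gives such a map the weight $n^{E-|K|}\prod_{e\in\G}\theta^2_{\text{image of }e}$. By \eqref{mix} and Lemma \ref{Ltree}(b), its total mass is
\[
\prod_{v\in K}\overline{h^{\deg v}}+o(1)=1+o(1).
\]
Note that $n^{|K|-E}n^{-r/3}=n^{-E/3}$. By \eqref{wbound}, the sum over the lengths is thus dominated by a Riemann sum of a Gaussian function. Up to an error that vanishes with $\delta$, we may assume that all $l_c$ lie in $[\delta n^{1/3},n^{1/3}/\delta]$.

We need three bounds on $Q$. A given vertex of $\G$ has a prescribed image with mass at most $C/n$. Two vertices at distance greater than $3\ell$ have prescribed images with mass at most $C/n^2$. A path in $\G$ of length at most $3\ell$ is mapped onto a prescribed walk $\g$ with mass at most $C\theta_\g^2/n$. To prove these, cut the chains at the prescribed vertices and bound each long piece by $C/n$. A short piece joins a prescribed vertex to a kernel vertex whose image is free, and different short pieces lead to different kernel vertices. The sum over such an image is at most $C$ by \eqref{mix}, just as for a long piece.

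If a map is not injective, take a closest pair of vertices with the same image. There are three cases.
\begin{itemize}
\item Their distance exceeds $3\ell$. Such maps have mass $O(n^{2/3}/n)$.
\item They are two neighbours of a kernel vertex. Such maps have mass at most $Cn^{-1}\sum_{x,y}\theta_{xy}^4=O(\eta)$.
\item The geodesic between them is mapped onto a simple cycle of length at most $3\ell$. The sum of $S_\g$ over all such cycles has expectation at most $\sum_{j\le3\ell}2^j\le N$. So these maps have expected mass at most $Nn^{1/3}/n$.
\end{itemize}
Thus the injective maps have mass $1+o(1)$, with an error that is small in expectation. By the first of the three bounds and $\overline{|h-1|}=o(1)$, we also have $\tau(\g_i)/|\g_i|\to1$ in $Q$-measure. Hence \eqref{wlim} applies.

Suppose that the chain $c$ is traversed by the circuits $i(c)$ and $i'(c)$. The contribution of the diagram is then, up to $o(1)$,
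\[
\P(\CE_n)\,n^{-E/3}\sum_{l_1,\dots,l_E}\ \prod_c(\omega_{i(c)}\omega_{i'(c)})^{l_c}\prod_{i=1}^rW_{\chi_i}\big(|\g_i|n^{-1/3}\big).
\]
If some chain is shared by circuits of opposite signs, this Riemann sum alternates and tends to zero. Otherwise it tends to an integral that depends only on the diagram and the $\chi_i$. In the latter case circuits of opposite signs have no common vertex, because two passages through a vertex of degree at most $3$ share an edge. The diagram is then the disjoint union of an arbitrary diagram for the plus signs and an arbitrary diagram for the minus signs, and the integral factorizes. Summing over the diagrams and restoring the first terms of \eqref{Y} proves Theorem \ref{T4}. $\Box$

\subsection{Proof of Theorem \ref{T1}}

{\it Truncation.} Choose $\eta\to0$ so slowly that $\eta\ge(\log n)^{-1/2}$ and $n\rho\,\P(a^2>\eta\rho)\to0$. If $V_4<\infty$, we require also $\rho\,\E[a^2;a^2>\eta\rho]\to0$. Replace by zero every $a_{xy}$ with $a_{xy}^2>\eta\rho$. With probability tending to one this does not change $H$. We check (C) for the truncated matrix.

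Clearly $n\E S_{12}\to1$. With $\vk_n=\rho_n/\log n$,
\[
\Lambda_n(t)\le t\int_0^{\eta\rho_n}e^{tu/\vk_n}\,\P(a^2>u)\,du.
\]
These integrands have a common integrable majorant. This is clear for bounded $a$. Otherwise put $\delta=1/(2t)$ and consider the interval $[\delta\rho_m,\delta\rho_{m+1}]$ for $m_0\le m<n$, with $m_0$ large. By regularity, its length is at most $\delta\rho_m/m$, and $e^{tu/\vk_n}\le\sqrt{m+1}$ on it. By \eqref{tail}, $\P(a^2>u)\le1/(m\rho_m)$ on it. The claim follows because $\sum_m m^{-3/2}<\infty$.

Consequently $\Lambda(t)\le t$ if $\vk=\infty$, and $\Lambda(t)\le\vk\,\E(e^{ta^2/\vk}-1)<\infty$ otherwise. In the second case $\sup_t(2t-\Lambda(t))\ge\vk/\vk_*>1$. So (C) holds, and $\CL\to2$ by Lemma \ref{Ltree}.

\medskip
{\it From moments to point processes.} We follow the scheme of \cite{S}. By Theorem \ref{T4} and Markov's inequality for $X^++X^-$, we may remove from $\Omega_n$ the event $\|H\|>\CL(1+n^{-1/2})$. Let $\Xi^\pm$ be the point process of the numbers $2n^{2/3}\log(\pm\lambda_j/\CL)$, where $\pm\lambda_j>0$. Eigenvalues with $|\lambda_j|\le\CL(1-n^{-1/2})$ contribute $o(1)$ to the sums below. Hence, on $\Omega_n$,
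\[
\int e^{\chi x}\,\Xi^\pm(dx)=X^\pm(\chi)+o(1)\big(1+X^+(\chi)+X^-(\chi)\big).
\]
Condition on $\CE_n\cap\Omega_n$. By Theorem \ref{T4} and the continuity theorem for Laplace transforms, the mixed moment measures of $(\Xi^+,\Xi^-)$, multiplied by $e^{x_1+\dots+x_r}$, converge weakly. So the mixed moments of the variables $\int f\,d\Xi^\pm$ converge, for all bounded continuous $f$ with support bounded from below. The limits do not depend on the ensemble, and they factorize between the two signs.

To identify them, take $\rho=n$ and $a=\pm1$. Then (C) holds and $\CL=2\sqrt{1-2/n}$. By \cite{S}, any fixed number of the top eigenvalues of this Wigner matrix converge jointly, after rescaling, to the Airy$_1$ points. The limits are therefore the moments of two independent Airy$_1$ processes.

These moments determine the law, since the number of Airy$_1$ points in a half-line $[x,\infty)$ has exponential moments. (Every second point of the superposition of two independent GOE spectra of sizes $n$ and $n+1$ forms a GUE spectrum \cite{FR}, and the GUE count is a sum of independent Bernoulli variables with bounded mean.) Since $\CL\to2$, we obtain \eqref{airy}. $\Box$

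\subsection{Proof of Theorem \ref{T2}}

We keep the truncated matrix. Put $\nu=n\E S_{12}^2$, so that $c/n\le\nu\le2\eta$. Let $c_n$ be a median of $\CL-\bar\a$. We claim that
\begin{equation}\label{lin}
\CL=c_n+\bar\a+o_\P\big(\sqrt{\nu/n}\big).
\end{equation}
Let $\Theta\in[0,1]$ be a Lipschitz function of $\max_y|\a_y-1|$ that equals $1$ on $[0,1-2\vep]$ and vanishes on $[1-\vep,\infty)$. Let $f$ be the product of $\Theta$ and the point of $[-1,1]$ closest to $(\CL-\bar\a-c_n)\sqrt{n/\nu}$. We apply the Efron--Stein inequality to $f$.

Resample one variable $S_{xy}$. The sums $\a_x-S_{xy}$ and $\a_y-S_{xy}$ are independent of $S_{xy}$ and $S'_{xy}$. The factor $\Theta$ changes by at most $C|S_{xy}-S'_{xy}|$, and only if one of these two sums lies outside $[3\vep,2-3\vep]$. By Lemma \ref{Ltree}(a), the changes of $\Theta$ contribute $O(n\nu\cdot n^{-1-\vep})=o(1)$ to the variance.

The change of the second factor matters only if $S,S'\in\CB$. At a total cost $O(n^2n^{-3})$ we may then assume $S,S'\in\CG$. By Lemma \ref{Ltree}(d), $\CL-\bar\a$ changes by at most
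\[
Cn^{-1}|S_{xy}-S'_{xy}|\,\big(|\a_x-S_{xy}-1|+|\a_y-S_{xy}-1|+o(1)\big).
\]
This has mean square $o(\nu/n^3)$. Hence $\operatorname{Var}f\to0$. Since $\P(\Theta=1)\to1$ and $c_n$ is a median, $f\to0$ in probability. This is \eqref{lin}.

Lemma \ref{Ltree}(e) and Markov's inequality give
\begin{equation}\label{loc}
\CL=2+O_\P\big(\nu+|n\E S_{12}-1|\big).
\end{equation}
So far only (C) was used. If $V_4<\infty$, then $\nu\sim V_4/\rho$ and $n\E S_{12}=1+o(1/\rho)$. So $L_n:=c_n+\E\bar\a$ equals $2+O(1/\rho)$.

The variable $\bar\a=2n^{-1}\sum_{x<y}S_{xy}$ has variance $O(\sigma_n^2)$. If $\rho=o(n)$, its variance is asymptotic to $\sigma_n^2$ and its summands are uniformly $o(\sigma_n)$, so $(\bar\a-\E\bar\a)/\sigma_n\Rightarrow\mathcal N$. Finally, $\CL$ is determined by $S$, so it is asymptotically independent of the vector in \eqref{airy}, by the last assertion of Theorem \ref{T1}. Since $\|H\|=\max(\lambda_1,-\lambda_n)$, Theorem \ref{T2} follows. $\Box$

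\section{Auxiliary statements}

We prove Lemma \ref{Ltree} in Subsections 5.1--5.4. The set $\CG$ is obtained from $\CB$ by removing three events of probability $O(n^{-3})$: two in Subsection 5.1 and one in Subsection 5.3.

\subsection{The random weighted graph}

A sum $\Sigma$ of $j$ independent copies of $S_{12}$ satisfies
\begin{equation}\label{chern}
\E\,n^{t\Sigma}\le n^{j\Lambda_n(t)/n},\qquad t\in\mathbb R.
\end{equation}
Since $e^{-x}\le e^x-2x$ for $x\ge0$, we have $\Lambda_n(-t_0)\le\Lambda(t_0)-2t_0+o(1)$. Taking $t=\pm t_0$ gives the first claim of Lemma \ref{Ltree}(a) for small $\vep$.

Split $S=S^{(1)}+S^{(2)}$, where $S^{(2)}$ keeps the elements greater than $R=(\log n)^{-2/3}$. The analogue of $\Lambda_n(t)$ for $S^{(2)}$ is at most $n^{-tR}\Lambda_n(2t)=o(1)$, for each $t>0$. So $n\E S^{(2)}_{12}\to0$. By \eqref{chern} with large $t$, all row sums of $S^{(2)}$ are $o(1)$ outside an event of probability $O(n^{-3})$.

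For $S^{(1)}$ we use \cite[Corollary 3.12 and Remark 3.13]{BvH}. If a symmetric matrix has independent centred elements bounded by $R$, and the variances in each row sum to at most $v$, then its norm exceeds $C\sqrt v+u$ with probability at most $n\exp(-cu^2/R^2)$. Take $v=2R$ and $u=(\log n)^{-1/12}$. We obtain $\|S-J/n\|=o(1)$ outside an event of probability $O(n^{-3})$.

The next lemma is a weighted form of the familiar fact that sparse random graphs have no small subgraphs with many cycles; compare \cite{Bo}. Heavy paths have length at most $\log n/\log(1/\eta)=o(\log n)$.

\begin{lemma}\label{Lloops}
The following holds on $\CB$ outside an event of probability $O(n^{-3})$. For all $x,y,j$ there are at most $120^j$ heavy paths of length $j$ from $x$ to $y$. For every constant $C$ and every $\ell=o(\log n)$,
\begin{equation}\label{loops}
\max_y\sum_{\g:\,y\to y,\ 1\le|\g|\le3\ell}C^{|\g|}S_\g=o(1).
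\end{equation}
\end{lemma}

\begin{proof}
Build the union of the heavy paths from $x$ to $y$ one path at a time. After the first, each path that adds an edge increases the cycle rank, because the new vertices have degree at least $2$. So if the union has cycle rank at least $60$, the same is true for a union $\G$ of at most $61$ heavy paths. This $\G$ is connected, has $o(\log n)$ vertices, and satisfies $\prod_{e\in\G}S_e\ge n^{-54.9}$.

On the other hand, choose a spanning tree on $v$ vertices and $i$ further edges. The expected total weight of all connected graphs of this size with cycle rank at least $60$ is at most
\[
\sum_v\sum_{i\ge60}4^vv^{2i}n^v(2/n)^{v-1+i}\le Nn^{-59}.
\]
By Markov's inequality, we may assume that every union has cycle rank at most $59$. It has at most two leaves, so its degrees are at most $120$. This proves the first claim.

The heavy paths contribute at most $\sum_{j\ge1}(120C\eta)^j=o(1)$ to \eqref{loops}. Write a light path as $\g_1(u,v)\g_2$, where $\g_1$ is its longest heavy initial part. Then $S_{\g_1}S_{uv}\le n^{-9/20}(S_{\g_1}+S_{uv})$. For fixed $v$, the sum of the right side over $\g_1$ and $u$ is at most $Nn^{-9/20}$, by the first claim and $\a\le2$. The sum of $S_{\g_2}$ over $v$ and $\g_2$, performed backwards from $y$, is at most $N$. Since $C^{3\ell}\le N$, \eqref{loops} follows.
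\end{proof}

\subsection{The linearized equation}

Put $\la f,f'\ra=n^{-1}\sum_{x,y}S_{xy}f_{xy}f'_{xy}$ and $\|f\|^2=\la f,f\ra$. Let $T=T(z)=g(z)^2A$, and fix $M=2/\vep$. The next lemma is deterministic. Its error terms depend only on $M$ and on the error terms in the hypotheses.

\begin{lemma}\label{Lperron}
Let $S$ be symmetric and non-negative, with zero diagonal, elements at most $\eta$, row sums at most $2$, and $\|S-J/n\|=o(1)$. Let $z\in[\CL,3]$ and $g(z)\le M$, and put $m=\overline{G(z)}$. Then
\[
m+1/m=z+o(1),\qquad1/3\le m\le1+o(1).
\]
The spectral radius of $T$ satisfies $\rr=m^2+o(1)$ and $\rr\le1$. There are non-negative right and left eigenvectors $\psi,\phi$ with $\la1,\psi\ra=\la1,1\ra$, $\la\phi,\psi\ra=1$, $\|\psi\|_\infty\le N$ and
\[
\|\psi-1\|+\|\phi-1\|+\frac1n\sum_y\big((G_y-m)^2+(\psi_{yy}-1)^2\big)=o(1).
\]
For a suitable $\ell=o(\log n)$,
\begin{equation}\label{gap}
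\|T^jf-\rr^j\la\phi,f\ra\psi\|_\infty\le2^{-j}n^{-3}\|f\|,\qquad j\ge\ell.
\end{equation}
\end{lemma}

\begin{proof}
We have $g\ge1/z$, and $g_{xy}=G_y+O(\eta)$ by \eqref{sym}. Hence $1/G=z-SG+O(\eta)$, which equals $z-m+o(1)$ in mean square over the vertices. This gives $G=m+o(1)$ in mean square and $m(z-m)=1+o(1)$.

By the Schwarz inequality, $n^{-1}\sum_y\hat f_y^2\le2\|f\|^2$. So $\|Tf\|\le C\|f\|$ and $\|Tf\|_\infty\le C\sqrt n\|f\|$. Up to errors of norm $o(\|f\|)$,
\[
(Tf)_{xy}=G_y^2\hat f_y,\qquad(T^2f)_{xy}=G_y^2\,\big(S(G^2\hat f)\big)_y=m^4\la1,f\ra.
\]
Thus $T^2$ is within $o(1)$ of $m^4$ times the orthogonal projection on the constants. It has one simple eigenvalue near $m^4$, whose spectral projection $P$ is within $o(1)$ of that projection, and $\|T^2(1-P)\|=o(1)$. By the Perron--Frobenius theorem, $P=\psi\la\phi,\cdot\ra$ with $\psi,\phi\ge0$, and $\rr=m^2+o(1)$.

On pairs with $S_{xy}=0$ we define $\psi$ by $\psi=\rr^{-1}T\psi$. In particular $\psi_{yy}=\rr^{-1}G_y^2\hat\psi_y$, which is $1+o(1)$ in mean square. The bounds $\|T^2(1-P)\|=o(1)$ and $\|Tf\|_\infty\le C\sqrt n\|f\|$ give \eqref{gap}. Taking $f=1$ and $j=\ell$ there gives $\|\psi\|_\infty\le N$.

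Finally, for $z>\CL$ the positive function $v=-\partial_zg$ satisfies $v=g^2+Tv$, so $\rr<1$. The case $z=\CL$ follows by continuity.
\end{proof}

We enlarge $\ell$, if necessary, so that all heavy paths are shorter than $\ell$.

\subsection{Removal of one vertex}

We now pass from estimates in mean square to uniform ones. As in the analysis of typical vertices in \cite{ADK2}, we use that a row of $S$ is independent of the rest of the matrix.

Let $S'$ be $S$ with row and column $y$ set to zero. Since this row has Euclidean norm at most $\sqrt{2\eta}$, we still have $\|S'-J/n\|=o(1)$. Let $z'\in n^{-1}\mathbb Z\cap(0,3]$. In this subsection primes refer to $(S',z')$. If this pair satisfies the hypotheses of Lemma \ref{Lperron}, put
\[
U=\{v:\ |G'_v-m'|+|\psi'_{vv}-1|>\delta_n\},
\]
where $\delta_n\to0$ so slowly that $|U|\le\delta_nn$. Otherwise put $U=\emptyset$. The set $U$ is independent of row $y$. By \eqref{chern} with large $t$ and a union bound, outside an event of probability $O(n^{-3})$,
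\begin{equation}\label{typ}
\sum_{v\in U}S_{yv}=o(1)\qquad\text{for all }y\text{ and }z'.
\end{equation}
This completes the definition of $\CG$. From now on $S\in\CG$.

\medskip
{\it The Green function.} Suppose that $z\in[\CL,3]$ and $g=g(z)\le M$. Choose $z'\in[z,z+1/n)$. Then $\D=g-g'\ge0$, and Lemma \ref{Lperron} applies to both $(S,z)$ and $(S',z')$. It gives $m'=m+o(1)$. Subtracting the two equations \eqref{cav},
\begin{equation}\label{diff}
\D+\D^2/g'=T\D+g^2b,\qquad b=z'-z+(A-A')g'.
\end{equation}
Let $I_y$ be the indicator of the pairs whose second coordinate is $y$. Then $\|I_y\|^2\le2/n$ and $0\le(A-A')1\le AI_y+2I_y$. Pair \eqref{diff} with $\phi$ and use $\rr\le1$. We get $\la\phi,\D^2\ra\le Cn^{-1/2}$, and so $\la\phi,\D\ra\le Cn^{-1/4}$. Now iterate the inequality $\D\le T\D+g^2b$ exactly $\ell$ times and use \eqref{gap}:
\begin{equation}\label{negl}
\D\le Nn^{-1/4}+\sum_{j=0}^{\ell}C^{j+1}A^jI_y.
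\end{equation}

Call a function $f$ \emph{negligible} if $|f|$ has a bound of this form with the sum extended to $j\le2\ell$. The quantity $\sum_vS_{yv}(A^jI_y)_{yv}$ is the total $S$-weight of the paths of length $j+1$ from $y$ to $y$. So by \eqref{loops} a negligible $f$ satisfies $\hat f_y=o(1)$. It also satisfies $\|f\|\le Nn^{-1/4}$.

Since $\D$ is negligible and $g'_{yv}=G'_v$, relation \eqref{typ} gives $\hat g_y=m\a_y+o(1)$. Therefore
\begin{equation}\label{Gy}
1/G_y=z-m\a_y+o(1)\ge\vep-o(1),
\end{equation}
where we used $z\ge2-o(1)$ and $m\le1+o(1)$. As $g_{xy}\le G_y$, the bound $g(z)\le M$ improves to $g(z)\le3M/4$.

Since the row sums are at most $2$, we have $\CL\le2\sqrt2$ and $g(3)\le1$. By continuity $g(z)\le M$ on $(\CL,3]$, and by monotone convergence also at $z=\CL$. If $\rr<1$ at $z=\CL$, the implicit function theorem continues $g$ analytically through $\CL$, contrary to Pringsheim's theorem. So $\rr=1$ there. It follows that $m=1+o(1)$ and $\CL=2+o(1)$, and \eqref{Gy} gives $g_{xy}=(2-\a_y)^{-1}+o(1)$.

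\medskip
{\it The eigenvector.} Let $z=\CL$. Then
\[
\psi-T'^{\,\ell}\psi=\sum_{j<\ell}T'^{\,j}(T-T')\psi,\qquad0\le(T-T')\psi\le C\|\psi\|_\infty(\D+AI_y+I_y).
\]
By \eqref{negl}, the function $(\psi-T'^{\,\ell}\psi)/\|\psi\|_\infty$ is non-negative and negligible. By \eqref{gap}, $T'^{\,\ell}\psi=c'\psi'+O(n^{-3})$ for a number $c'$. In the norm defined by $S'$, the functions $\psi-1$, $\psi'-1$ and $\psi-c'\psi'$ are all $o(1)$. So $c'=1+o(1)$ and $\|\psi'\|_\infty\le2\|\psi\|_\infty$.

Since $\psi'_{yv}=\psi'_{vv}$ and $\|\psi\|_\infty\ge1$, relation \eqref{typ} gives $\hat\psi_y=\a_y+o(\|\psi\|_\infty)$ for every $y$. The equation $\psi=g^2A\psi$ now shows first that $\psi$ is bounded, and then that
\begin{equation}\label{psi}
\psi_{xy}=\frac{\a_y}{(2-\a_y)^2}+o(1).
\end{equation}
In particular $c\le\psi\le C$, and therefore $T^j1\le C$ for all $j$.

\subsection{End of the proof of Lemma \ref{Ltree}}

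The adjoint of $A$ is $(A^*f)_{yv}=\sum_{x\ne v}S_{xy}f_{xy}$. Using \eqref{sym}, one checks that $(G_y/g_{xy})^2\psi_{yx}$ is a left eigenvector of $T$. Thus $\pi=g^2\phi$ satisfies
\begin{equation}\label{pi}
\pi_{xy}=(1+o(1))\,G_y^2\psi_{yx},\qquad\sum_xS_{xy}\pi_{xy}=\psi_{yy}+o(1),\qquad\la\pi,1\ra=1+o(1).
\end{equation}

(c) By \eqref{gauge}, $p_j(x,y)=(G_xG_y)^{-1}\big(T^j(g^2I_y)\big)_{xx}$ for $j\ge1$. Summing over $y$ gives the first bound in \eqref{mix}. For $j\ge\ell$, relations \eqref{gap}, \eqref{psi} and \eqref{pi} give
\[
np_j(x,y)=\frac{\psi_{xx}\psi_{yy}}{G_xG_y}+o(1)=h_xh_y+o(1).
\]

(d) Now primes refer to $(S',\CL')$. By \eqref{cav} and the convexity of $1/g$,
\[
\CL'-\CL\ge(A-g^{-2})(g'-g)+(A'-A)g'.
\]
Pairing with $\pi$ annihilates the first term on the right. By \eqref{pi},
\[
\CL'-\CL\ge n^{-1}(S'_{xy}-S_{xy})\big(g'_{xy}\psi_{xx}+g'_{yx}\psi_{yy}+o(1)\big).
\]
Exchanging $S$ and $S'$ gives the opposite inequality. The row sums of $S$ and $S'$ differ by at most $\eta$, so (c) and \eqref{psi} give (d).

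(e) Put $e_y=\sum_vS_{yv}^2$, $\Psi_y=\psi_{yy}$ and $D=\overline{(\a-\bar\a)^2}+\bar e$. Note that $\overline{e^2}\le2D$. Since $g_{yv}=G_v+O(S_{yv})$ and $\psi_{yv}=\Psi_v+O(S_{yv})$,
\[
1/G=\CL-SG+O(e),\qquad\Psi/G^2=S\Psi+O(e).
\]
Write $SG=m\a+(S-J/n)(G-m)$. The variance of $1/G$ over the vertices is comparable with that of $G$. So the first equation gives $\overline{(G-m)^2}=O(D)$, and its average gives $\CL=1/m+m\bar\a+O(D)$. The average of the second equation is $\overline{\Psi(G^{-2}-\a)}=O(D)$, whence $m^{-2}=\bar\a+O(\sqrt D)$. It follows that $1/m+m\bar\a=2\sqrt{\bar\a}+O(D)$. Lemma \ref{Ltree} is proved. $\Box$

\subsection{Proof of Lemma \ref{Llocal}}

Square-root singularities of systems like \eqref{cav} are classical; see \cite{La}. We need a version that is uniform in $n$. The function $g-\D$ solves \eqref{cav} at the point $z$ if and only if
\[
(1-T)\D+\D^2/(g-\D)=(z-\CL)g^2.
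\]
Substitute $\D=u\psi+u^2f$ with $\la\phi,f\ra=0$, and $z=\CL+\kappa u^2$. We obtain
\[
\kappa g^2-(1-T)f=\frac{(\psi+uf)^2}{g-u\psi-u^2f}.
\]
By \eqref{gap} and $T^j1\le C$, the linear map of $(\kappa,f)$ on the left has an inverse of norm $O(\ell)$ in the supremum norm. For $|u|\le(\log n)^{-3}$ the contraction principle gives an analytic solution of size $O(\log n)$. It satisfies $\kappa(0)=\la\phi,\psi^2/g\ra/\la\phi,g^2\ra=1+o(1)$.

For small $u>0$, both $\tilde g=g-\D$ and $g(z)$ are positive solutions of \eqref{cav} strictly below $g$. Their difference is fixed by the operator $\tilde g\,g(z)A$, whose spectral radius is less than one. So they coincide.

Put $z=\CL e^\zeta$ and $w=\sqrt{2\zeta}$. By Cauchy's estimates, $w=u\sqrt{2\kappa(0)/\CL}\,(1+O(|u|\log^4n))$, and this relation can be inverted for $|w|\le(\log n)^{-5}$. Hence
\begin{equation}\label{sqrt}
\log\frac{g_{xy}(\CL e^\zeta)}{g_{xy}}=-\beta_{xy}w+O(N|w|^2),\qquad\beta_{xy}=h_y+o(1),
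\end{equation}
where the remainder is analytic in $w$ on this disc. Together with $|g_e(z)|\le g_e(|z|)$, this gives \eqref{decay}.

For $s\equiv k\pmod2$ and any $\sigma>0$,
\[
q_s(\g)=\frac1{\pi s^2}\int_{-\pi/2}^{\pi/2}e^{s\zeta}F''(\zeta)\,d\vartheta,\qquad\zeta=\sigma+i\vartheta.
\]
We take $\sigma=\max(1/s,\,c_1^2k^2/s^2)$ with a small constant $c_1$, and put $d=n^{-1/100}$.

Let $|\vartheta|\ge d$. The coefficients of $z^{-1}$ and $z^{-3}$ in $g_{xy}(z)$ are $1$ and $\a_y-S_{xy}\ge\vep/2$. Hence $|g(z)|\le(1-cd^2)g$. So the inverse of $1-g(z)^2A$ has norm at most $Cd^{-2}$ in the supremum norm. Differentiating \eqref{cav}, we bound the first two derivatives of $g(z)$ by $Cd^{-2}$ and $Cd^{-6}$. Thus $|F''|\le Cd^{-10}e^{-ckd^2}$. Since $k/s=o(d^2)$, this range contributes at most $Cs^{-2}d^{-10}e^{-k^2/s}=o(s^{-3/2})e^{-k^2/s}$.

Let $|\vartheta|\le d$. Here $\operatorname{Re}w\ge|w|/\sqrt2$, and \eqref{sqrt} may be differentiated. Since $c\le\beta\le C$,
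\[
|F''|\le C\big(k^2|\zeta|^{-1}+k|\zeta|^{-3/2}\big)e^{-2ck\sqrt{|\zeta|}}\le Ck|\zeta|^{-3/2}e^{-ck\sqrt{|\zeta|}}.
\]
This range contributes at most $Cks^{-3/2}\exp(s\sigma-ck\sqrt\sigma)$. For small $c_1$ this proves the upper bound.

If $k=O(\sqrt s)$, take $\sigma=1/s$ instead, and let $\tau=\tau(\g)$. For $|\vartheta|\le R/s$ with fixed $R$, \eqref{sqrt} gives $F''=(e^{-\tau\sqrt{2\zeta}})''+o(ks^{3/2})$. For both functions, the range $|\vartheta|>R/s$ contributes at most $(CR^{-1/2}+o(1))ks^{-3/2}$. The asymptotic formula now follows from
\[
\frac1{2\pi i}\int_{\sigma-i\infty}^{\sigma+i\infty}e^{s\zeta-\tau\sqrt{2\zeta}}\,d\zeta=\frac\tau{\sqrt{2\pi s^3}}\,e^{-\tau^2/2s}.\qquad\Box
\]

\section{Counting even walks}

In this section we prove Lemma \ref{Lcount}. Let $S\in\CG$, and let $\G$ be the graph of an even $r$-tuple of total length at most $k$. It has $E\le k$ chains, and $|K|\le2E$. Let $d_v$ be the degree of $v\in K$. We call $v$ \emph{regular} if all its chains are long and either $v$ is unmarked with $d_v=3$, or $v$ is marked with $d_v\le2$.

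\subsection{Paths inside a small graph}

Let $R(x,y)$ be the sum of $\theta_\g$ over all paths from $x$ to $y$ inside $\G$, including the trivial path if $x=y$. The weight appears here to the first power. Put $R_v=\sum_{y\in K}R(v,y)$.

\begin{lemma}\label{LR}
For every $v\in K$ we have $R_v\le N\sqrt E$. If $v$ is regular, then $R_v\le1+n^{-1/4}$.
\end{lemma}

\begin{proof}
Cut off from a path its shortest light initial part, and repeat until the remainder is heavy. Each part cut off is a heavy path followed by an edge of $\G$. By Lemma \ref{Ltree}(b), there are at most $2kN$ such parts with a given starting point. Each has weight at most $C^\ell n^{-9/20}$, so their total weight is at most $1/2$.

There are at most $N|K|$ heavy paths from a given point to $K$. By \eqref{mix} and the Schwarz inequality, their total weight is at most $(N|K|\cdot C\ell)^{1/2}$. Summing the geometric series gives the first claim.

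A non-trivial path from a regular vertex to $K$ begins with one of at most three long chains, each of weight at most $Cn^{-1/2}$ by \eqref{mix}. So these paths have total weight at most $Nn^{-1/2}\sqrt k\le n^{-1/4}$.
\end{proof}

\subsection{Tuples with a given graph}

Fix $\G$ and the positions of the $2r$ ends of the paths. Put $m_v=2d_v-4$ for an unmarked $v\in K$. For a marked $v$, let $m_v$ be $2d_v$ plus the number of ends at $v$. Write $\theta_\G=\prod_{e\in\G}\theta_e$.

\begin{lemma}\label{Lports}
The sum of $\theta_{\g_1}\cdots\theta_{\g_r}$ over the even tuples with these data is at most
\[
\theta_\G^2\prod_{v\in K}C^{d_v}\,d_v!\,R_v^{m_v/2}.
\]
If all kernel vertices are regular, the tuples in which some chain is traversed more than twice contribute at most $n^{-1/4}\theta_\G^2\,C^{|K|}$.
\end{lemma}

\begin{proof}
Run through $\g_1,\dots,\g_r$ in this order, and call the first two traversals of each chain \emph{free}. The free traversals have total weight $\theta_\G^2$. We call their ends, together with the $2r$ ends of the paths, \emph{ports}. Thus each half-edge at a kernel vertex carries two ports, one for the first traversal and one for the second.

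When the free traversals are deleted, what remains is a collection of possibly trivial paths, which we call \emph{links}. They join the ports in pairs. The pairing and the links determine the tuple.

A passage through an unmarked vertex $v$ uses two different half-edges. So during the first two passages no half-edge at $v$ is used more than twice, and these two passages are trivial links. Their four ports can be chosen and paired in at most $(2d_v)^4\le C^{d_v}$ ways. After this, $m_v$ ports remain at each $v\in K$.

Let $v_i$ be the vertex of the $i$-th remaining port. The sum over the pairings and links is at most the hafnian of the symmetric non-negative matrix $(R(v_i,v_j))$. The square of the hafnian is at most the permanent, because ordered pairs of perfect matchings inject into permutations. If the $j$-th column is divided by $m_{v_j}$, the $i$-th row sum becomes $R_{v_i}$. A permanent is at most the product of the row sums. Hence the hafnian is at most $\prod_v(m_vR_v)^{m_v/2}$. Since $m_v\le2d_v+2r$, we have $m_v^{m_v/2}\le C^{d_v}d_v!$, and the first claim follows.

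If a chain is traversed more than twice, some link is non-trivial. Multiply the weight of every non-trivial link by $n^{1/4}$. If all kernel vertices are regular, the modified $R_v$ are at most $2$ by Lemma \ref{LR}. The same argument then gives the second claim.
\end{proof}

\subsection{Sum over the graphs}

There are boundedly many patterns of coincidences among the $2r$ ends. Fix one of them; it labels the marked vertices. Suppose that there are $\mathsf a$ regular and $\mathsf b$ irregular unmarked kernel vertices. Label the vertices of each kind, and order the half-edges at every kernel vertex. Each graph is then counted $\mathsf a!\,\mathsf b!\prod_vd_v!$ times.

Declare each half-edge long or short. At the vertex $v$ this can be done in at most $2^{d_v}$ ways; let $d_v''$ be the number of its short half-edges. Suppose that there are $E_1$ long and $E_2$ short chains. The kernel vertices have at most $n^{|K|}$ positions. We bound the $R_v$ by Lemma \ref{LR} and sum $\theta_\G^2$ as follows.

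The long half-edges have at most $2^{E_1}E_1!$ pairings, and the lengths of the long chains can be chosen in at most $k^{E_1}/E_1!$ ways. By \eqref{mix}, the long chains contribute at most $(Ck/n)^{E_1}$ on $\CG$.

After this we use $\theta_e^2\le CS_e$ on the short chains, drop the indicator of $\CG$, and take the expectation. The edges of $\G$ are distinct, so each short chain contributes at most $\sum_{j<\ell}n^{j-1}(C/n)^j\le N/n$. The short half-edges have at most $(2E)^{E_2}$ pairings. So the short chains contribute at most $(NE/n)^{E_2}$.

The factors $d_v!$ cancel those of Lemma \ref{Lports}. Hence $Z$ is at most
\begin{equation}\label{sum}
C\sum\frac1{\mathsf a!\,\mathsf b!}\prod_{v\in K}\Phi_v,\qquad
\Phi_v=C^{d_v}\,n\Big(\frac kn\Big)^{d_v/2}\Big(\frac{NE}k\Big)^{d_v''/2}\tilde R_v^{\,m_v/2}.
\end{equation}
Here $\tilde R_v=2$ for regular and $\tilde R_v=N\sqrt E$ for irregular vertices. The sum runs over $\mathsf a$, $\mathsf b$ and the numbers $d_v,d_v''$, subject to $E=\frac12\sum_vd_v\le k$.

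A regular unmarked vertex has $\Phi_v\le C\mathsf x$. An irregular unmarked vertex of degree $d$ has either $d\ge4$, or $d=3$ and $d''\ge1$. In both cases, since $E\le k\le Nn^{1/3}$,
\[
\Phi_v\le N^dn^{1-d/3}(E/k)^{d''/2}E^{(d-2)/2}\le E\,N^dn^{-(d-2)/6}\le E\,n^{-d/20}.
\]
A regular marked vertex of degree $2$ has $\Phi_v\le Ck$. By the same computation, an irregular marked vertex of degree $d\ge2$ has $\Phi_v\le E^Ck\,n^{-d/20}$. A marked vertex of degree $1$ has $\Phi_v\le E^Cn$.

The powers of $E$ are absorbed by the inequality
\[
E^{\mathsf b+C}/\mathsf b!\le C'e^{2E}=C'\prod_{v\in K}e^{d_v}.
\]
Now the sum \eqref{sum} factorizes over the vertices. The regular unmarked vertices give $\sum_{\mathsf a}(C\mathsf x)^{\mathsf a}/\mathsf a!=e^{C\mathsf x}$. The irregular unmarked ones give $\sum_{\mathsf b}n^{-c\mathsf b}$. Each of the at most $2r$ marked vertices gives at most $Cn$. This proves (a).

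For circuits there are at most $r$ marked vertices, and all degrees are at least $2$. A marked vertex then gives $Ck$ if it is regular and $kn^{-c}$ otherwise. A non-generic tuple has an irregular vertex, or fewer than $r$ marked vertices, or it falls under the second claim of Lemma \ref{Lports}. In each case we gain a factor $n^{-c}$, which proves (b). Finally, (c) follows from $\sum_{\mathsf a\ge\mathsf a_0}(C\mathsf x)^{\mathsf a}/\mathsf a!\le2^{-\mathsf a_0}e^{2C\mathsf x}$. Lemma \ref{Lcount} is proved. $\Box$

\section{Estimates from below}

{\it Proof of Theorem \ref{T3}.} (a) The sequence $\rho_n$ is regular, $\vk=\infty$, and $n\rho\asymp(\sqrt\rho)^{2+2/\mu}$. So \eqref{power} implies \eqref{tail}, and Theorem \ref{T1} applies.

Condition \eqref{power} also gives $\P(|a|>t)=O(t^{-4})$. For the truncated matrix, both $\nu$ and $|n\E S_{12}-1|$ are therefore $O(\rho^{-1}\log n)$. If $\mu>2/3$, then \eqref{loc} gives $\CL=2+o_\P(n^{-2/3})$, and \eqref{exact} follows from \eqref{airy}.

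Conversely, suppose that $t_j^{2+2/\mu}\P(|a|>t_j)\ge c$ along a sequence $t_j\to\infty$. Let $n=n_j$ be the largest integer with $3\sqrt{\rho_n}\le t_j$. Then $n\rho_n\P(|a|>3\sqrt{\rho_n})\ge c'$. The elements are independent, so with probability bounded away from zero one of them exceeds $3$ in absolute value. In that case $\|H\|\ge3$.

(b) Put $u=\max(2,\max_y\a_y)$. By the main theorem of \cite{TY}, for bounded centred $a$ and $\rho\to\infty$ the ratio of $\|H\|$ to $u/\sqrt{u-1}$ tends to one in probability. The diagonal elements present in \cite{TY} change both quantities by $o(1)$. It is therefore enough to find a row with $\a_y>2+c$.

Let $\mathcal I(v)=\sup_t(vt+1-\E e^{ta^2})$. This function is continuous on $(0,\infty)$, and $\mathcal I(2)=1/\vk_*$. For $y\le n^{1-c}$, the sums $\sum_{x>n^{1-c}}S_{xy}$ are independent. By the G\"artner--Ellis theorem with speed $\rho$, each of them exceeds $2+c$ with probability at least $\exp(-\rho\,(\mathcal I(2+c)+o(1)))$. For small $c$ this is at least $n^{-1+2c}$. So one of them exceeds $2+c$ with probability tending to one. $\Box$

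\section{Discussion}

Theorems \ref{T1} and \ref{T2} separate the two sources of randomness at the border of the spectrum. The absolute values of the elements determine the position $\CL$ of the border, which has Gaussian fluctuations of order $(n\rho)^{-1/2}$. The signs produce the Airy$_1$ processes around $\pm\CL$ on the scale $n^{-2/3}$. Thus the changes observed at $\rho=n^{2/3}$ in \cite{K} and at $\rho=n^{1/3}$ in \cite{HLY} concern only the mean and the variance of $\CL$. For bounded weights, the local statistics around $\CL$ stay the same until $\rho$ reaches $\vk_*\log n$.

Several questions are not settled here. The symmetry of $a$ is essential for our reduction to even walks, so the conjecture of \cite{HeK} for the adjacency matrix of the Erd\H os--R\'enyi graph remains open. We do not treat the critical case $\vk=\vk_*$, and we obtain no rate of convergence. Finally, the argument of Section 7 shows that \eqref{tail} with $\delta=9$ is always necessary, whereas we assume it for every $\delta>0$. The two conditions coincide for $\rho=n^\mu$. They differ when the largest elements of $H$ are of order one, as for Gaussian weights with $\rho\asymp\log n$. For Gaussian weights our condition $\rho\gg\log n$ has the right order, but we do not determine the critical constant.

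\begin{thebibliography}{99}
\small
\bibitem{ADK1} J. Alt, R. Ducatez and A. Knowles, Extremal eigenvalues of critical Erd\H os--R\'enyi graphs, {\it Ann. Probab.} {\bf 49} (2021).
\bibitem{ADK2} J. Alt, R. Ducatez and A. Knowles, Delocalization transition for critical Erd\H os--R\'enyi graphs, {\it Comm. Math. Phys.} {\bf 388} (2021).
\bibitem{A} N. Anantharaman, Some relations between the spectra of simple and non-backtracking random walks, arXiv:1703.03852.
\bibitem{BvH} A. Bandeira and R. van Handel, Sharp nonasymptotic bounds on the norm of random matrices with independent entries, {\it Ann. Probab.} {\bf 44} (2016).
\bibitem{BP} F. Benaych-Georges and S. P\'ech\'e, Localization and delocalization for heavy tailed band matrices, {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 50} (2014).
\bibitem{Bo} C. Bordenave, A new proof of Friedman's second eigenvalue theorem and its extension to random lifts, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 53} (2020).
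\bibitem{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau and J. Yin, Spectral statistics of Erd\H os--R\'enyi graphs II, {\it Comm. Math. Phys.} {\bf 314} (2012).
\bibitem{FS} O. Feldheim and S. Sodin, A universality result for the smallest eigenvalues of certain sample covariance matrices, {\it Geom. Funct. Anal.} {\bf 20} (2010).
\bibitem{FR} P. Forrester and E. Rains, Interrelationships between orthogonal, unitary and symplectic matrix ensembles, in {\it Random Matrix Models and Their Applications}, MSRI Publ. {\bf 40} (2001).
\bibitem{Han} Y. Han, Deformed Fr\'echet law for Wigner and sample covariance matrices with tail in crossover regime, arXiv:2402.05590.
\bibitem{HK} Y. He and A. Knowles, Fluctuations of extreme eigenvalues of sparse Erd\H os--R\'enyi graphs, arXiv:2005.02254.
\bibitem{HeK} J. Henheik and A. Knowles, Bernoulli flow for Erd\H os--R\'enyi graphs, arXiv:2609.15566.
\bibitem{HLY} J. Huang, B. Landon and H.-T. Yau, Transition from Tracy--Widom to Gaussian fluctuations of extremal eigenvalues of sparse Erd\H os--R\'enyi graphs, {\it Ann. Probab.} {\bf 48} (2020).
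\bibitem{HY} J. Huang and H.-T. Yau, Edge universality of sparse random matrices, arXiv:2206.06580.
\bibitem{K} O. Khorunzhiy, On high moments and the spectral norm of large dilute Wigner random matrices, arXiv:1107.5724.
\bibitem{La} S. Lalley, Finite range random walk on free groups and homogeneous trees, {\it Ann. Probab.} {\bf 21} (1993).
\bibitem{L} J. Lee, Higher order fluctuations of extremal eigenvalues of sparse random matrices, arXiv:2108.11634.
\bibitem{LS} J. O. Lee and K. Schnelli, Local law and Tracy--Widom limit for sparse random matrices, {\it Probab. Theory Related Fields} {\bf 171} (2018).
\bibitem{LY} J. O. Lee and J. Yin, A necessary and sufficient condition for edge universality of Wigner matrices, {\it Duke Math. J.} {\bf 163} (2014).
\bibitem{LZ} D.-Z. Liu and G. Zou, Edge universality for inhomogeneous random matrices, arXiv:2508.17838.
\bibitem{So} S. Sodin, The Tracy--Widom law for some sparse random matrices, {\it J. Stat. Phys.} {\bf 136} (2009).
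\bibitem{S} A. Soshnikov, Universality at the edge of the spectrum in Wigner random matrices, {\it Comm. Math. Phys.} {\bf 207} (1999).
\bibitem{TY} K. Tikhomirov and P. Youssef, Outliers in spectrum of sparse Wigner matrices, {\it Random Structures Algorithms} {\bf 58} (2021).
\bibitem{TW} C. Tracy and H. Widom, On orthogonal and symplectic matrix ensembles, {\it Comm. Math. Phys.} {\bf 177} (1996).
\bibitem{WF} Y. Watanabe and K. Fukumizu, Graph zeta function in the Bethe free energy and loopy belief propagation, {\it Adv. Neural Inf. Process. Syst.} {\bf 22} (2009).
\bibitem{W} E. Wigner, Characteristic vectors of bordered matrices with infinite dimensions, {\it Ann. of Math.} {\bf 62} (1955).
\end{thebibliography}

\end{document}
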